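\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dom}{\operatorname{dom}}

\title[The gradient conjecture for nonsmooth functions]{Subgradients along fibres, rotation bounds and the gradient conjecture for nonsmooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Thom's gradient conjecture, at finite points and at infinity, for Clarke subgradient curves of lower semi-continuous functions definable in any o-minimal structure. The radial projection of such a curve has length bounded independently of the curve and of the centre of projection. This gives directional convergence of the subgradient flow for nonsmooth, non-homogeneous neural networks, a question of Ji and Telgarsky. We then obtain directional convergence for steepest descent in the $\ell_p$ and Schatten norms, $1<p<\infty$, and construct a strictly convex semi-algebraic norm for which it fails.
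\end{abstract}

\maketitle

\section{Introduction}

Thom's gradient conjecture says that if a gradient trajectory $x(t)$ of an analytic function tends to a point $a$, then the secants $(x(t)-a)/|x(t)-a|$ converge. Its version at infinity asks whether $x(t)/|x(t)|$ converges when the trajectory is unbounded. Some tameness is needed, since both statements can fail for convex functions \cite{DHL}.

Kurdyka, Mostowski and Parusi\'nski \cite{KMP} proved the conjecture by showing that the secants trace a curve of finite length. Kurdyka and Parusi\'nski \cite{KP} extended it to polynomially bounded o-minimal structures, and to all o-minimal structures in the plane. Grandjean \cite{Gr} treated semi-algebraic functions at infinity.

Do, Jentzen and Kuckuck \cite[Theorem~1.1]{DJK} recently proved finite spherical length, at a point and at infinity, for the gradient trajectories of every $C^1$ function definable in an o-minimal structure. Theirs is the closest earlier result.

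Ji and Telgarsky \cite{JT} considered Clarke subgradient flows. They proved directional convergence for the exponential and logistic losses of homogeneous definable networks, once the data are separated. Cai et al.\ \cite{Cai} extended this to nearly homogeneous networks under a strong separability condition.

\subsection*{Motivations}
Ji and Telgarsky list the removal of homogeneity as an open problem. Their networks contain ReLU and max-pooling layers, so the loss is not $C^1$. Solutions of
\[
\dot x(t)\in-\partial f(x(t))
\]
need not be unique, and they may slide along, leave and re-enter the set where $f$ is nonsmooth. The general question is whether the gradient conjecture holds for this inclusion whenever $f$ is definable.

A second question concerns steepest descent in a non-Euclidean norm. For homogeneous networks, the accumulation points of the normalized parameters are studied in \cite{TVK}. One would like to know when there is only one.

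\subsection*{Contributions}
Our results are the following.
\begin{itemize}
\item For any definable function and any definable norm, we bound a rotation integral along steepest descent curves. The bound is independent of the curve and the centre, and is uniform in definable families (Theorem~\ref{thm:rotation}).

\item We deduce the gradient conjecture, at points and at infinity, for lower semi-continuous definable functions, together with a directional optimality condition at infinity (Theorem~\ref{thm:euclid}). Directional convergence for networks follows, without homogeneity or separability (Example~\ref{ex:networks}).

\item We prove the conjecture for the $\ell_p$ and Schatten $p$-norms with $1<p<\infty$ (Theorem~\ref{thm:lp}). Strict convexity of the norm is necessary but not sufficient (Example~\ref{ex:flat} and Theorem~\ref{thm:spiral}).
\end{itemize}

The method resembles a construction of Nguyen and Pham \cite{NP}. To define Clarke cones and subgradients at infinity, they fix a projection $\pi$ and let all points with $\pi(x)\to\infty$ act as a single base point. This produces one convex cone, whose polar carries the first-order information. We work with $\pi(x)=(\|x\|,-f(x))$. A single cone at infinity does not record how fast a curve turns, so we pool the subgradients over each value of $\pi$. The result is a field of convex cones in the plane that contains the projected velocity of every steepest descent curve. A suitable field of polar covectors then controls the rotation.

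Choosing a smallest gradient on each fibre is the talweg method of Kurdyka \cite{Ku}, used here with two parameters. Comparing planar line integrals through the sign of $d\omega$ goes back to Miele's method in optimal control \cite{Mi}. We do not use any earlier case of the gradient conjecture. We make no claim about discrete algorithms, and the alignment of subgradients is proved only in an integral sense.

Section~\ref{sec:prelim} collects the definitions. Section~\ref{sec:fibres} develops the planar construction, and Section~\ref{sec:main} applies it to descent curves. Non-Euclidean norms are discussed in Section~\ref{sec:norms}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean scalar product and norm. An o-minimal structure on the real field is fixed, and \emph{definable} refers to it. The symbol $\|\cdot\|$ denotes a definable norm on $\R^n$, with dual norm $\|\cdot\|_*$. For $f\colon\R^n\to\R\cup\{+\infty\}$ we put $\dom f:=\{f<+\infty\}$. A function has \emph{constant sign} on a set if it is everywhere positive, everywhere negative or identically zero there.

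\subsection{Definable sets and functions}
We use the following facts from \cite{vdD,DM}.
\begin{enumerate}[(D1)]
\item Given finitely many definable sets and maps, there is a finite decomposition into $C^2$ cells, compatible with the sets, on whose cells the maps are $C^2$. Definable functions of one variable are piecewise monotone. In a definable family the number of pieces is bounded, and the pieces form definable families. The boundary of a definable planar set has dimension at most one.
\item A definable family of nonempty sets has a definable selection.
\item A closed definable set has a finite definable $C^1$ stratification, compatible with finitely many given definable subsets, that satisfies Whitney's condition (a): if points $y_k$ of a stratum $S'$ tend to a point $y$ of a stratum $S$, and $T_{y_k}S'\to T$, then $T_yS\subset T$.
\end{enumerate}

\subsection{Subgradients and steepest descent curves}
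Let $f\colon\R^n\to\R\cup\{+\infty\}$ be definable. Its Clarke subgradient set $\partial f(x)$ consists of the vectors $\xi$ for which $(\xi,-1)$ lies in the Clarke normal cone to the epigraph at $(x,f(x))$.

\begin{definition}
A definable multifunction $G\colon\dom f\rightrightarrows\R^n$ is a \emph{stratified gradient} of $f$ if $\dom f$ has a finite partition into definable $C^1$ manifolds $M$ such that $f|_M$ is $C^1$ and
\[
\langle\xi,h\rangle=d(f|_M)(x)h\qquad\text{for } x\in M,\ \xi\in G(x),\ h\in T_xM.
\]
\end{definition}

If $f$ is lower semi-continuous, then $\partial f$ is a stratified gradient. This is the projection formula of Bolte, Daniilidis, Lewis and Shiota \cite{BDLS}. Definable conservative fields, such as those computed by backpropagation, are stratified gradients as well \cite{BP}.

\begin{definition}
A \emph{steepest descent curve} of $(f,G)$ is a locally absolutely continuous map $x\colon J\to\dom f$, on an interval $J$, such that $f\circ x$ is nonincreasing and, for almost every $t$ with $\dot x(t)\ne0$, some nonzero $\xi\in G(x(t))$ satisfies
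\[
\langle\xi,\dot x(t)\rangle=-\|\xi\|_*\|\dot x(t)\|.
\]
A \emph{subgradient curve} is a locally absolutely continuous solution of $\dot x\in-\partial f(x)$ in $\dom f$ along which $f$ is nonincreasing.
\end{definition}

Subgradient curves are steepest descent curves for the Euclidean norm.

\begin{lemma}\label{lem:tangent}
Let $S\subset\R^k$ be a $C^1$ submanifold and $g\colon J\to\R^k$ a map. Then $\dot g(t)\in T_{g(t)}S$ for all but countably many $t\in g^{-1}(S)$ at which $g$ is differentiable.
\end{lemma}

\begin{proof}
The set $g^{-1}(S)$ has countably many isolated points. At any other point, $\dot g(t)$ is a limit of difference quotients taken in $S$.
\end{proof}

Apply this to $(x,f\circ x)$ and the graphs of the functions $f|_M$. If $x$ and $f\circ x$ are differentiable almost everywhere, then for almost every $t$,
\begin{equation}\label{eq:chain}
(f\circ x)'(t)=\langle\xi,\dot x(t)\rangle\qquad\text{for all }\xi\in G(x(t)).
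\end{equation}
In particular, the monotonicity of $f\circ x$ in the definitions above is automatic when $f$ is locally Lipschitz on its domain.

\section{Subgradients along fibres}\label{sec:fibres}

Fix a definable function $f$ and a stratified gradient $G$. Let
\[
\pi(x):=(\|x\|,-f(x)),\qquad x\in\dom f,
\]
and write $z=(r,v)$ for points of the plane. The pair $(f,G)$ may depend definably on parameters. All the sets and selections below are then definable in those parameters.

\begin{definition}
The set of \emph{subgradients along the fibre over $z$} is
\[
G[z]:=\{\lim\xi_k\mid \xi_k\in G(x_k),\ \pi(x_k)\to z\}.
\]
\end{definition}

Let $W$ be the closure of $\{(x,-f(x),\xi)\mid\xi\in G(x)\}$, taken separately for each value of the parameters. Since balls are compact,
\[
G[z]=\{\xi\mid (x,v,\xi)\in W\text{ for some $x$ with }\|x\|=r\},
\]
and this set is closed.

\begin{lemma}\label{lem:contact}
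\begin{enumerate}[\rm (i)]
\item Every $C^1$ curve $(\gamma,v,\xi)$ in $W$ satisfies $\dot v=-\langle\xi,\dot\gamma\rangle$.
\item The set $V:=\{v\mid (x,v,0)\in W\text{ for some }x\}$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use (D3) to stratify the closure of the graph of $-f$, compatibly with the graphs of the functions $-f|_M$. For $\xi\in G(x)$, the vector $(\xi,1)$ is normal to the stratum through $(x,-f(x))$. By condition (a), $(\xi,1)$ is normal to the stratum through $(x,v)$ for every $(x,v,\xi)\in W$. Lemma~\ref{lem:tangent} gives the identity outside a countable set, and continuity gives it everywhere.

(ii) Otherwise $V$ contains an interval. By (D1) and (D2), $W$ then contains a $C^1$ curve $v\mapsto(\gamma(v),v,0)$, contrary to (i).
\end{proof}

Put
\[
Z:=\{z\mid r>0,\ v\notin V,\ G[z]\ne\emptyset\},\qquad m(z):=\min_{\xi\in G[z]}\|\xi\|_*\quad(z\in Z).
\]
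Then $m>0$. By (D2) there are definable maps $\Gamma,\eta\colon Z\to\R^n$ with
\[
\|\Gamma\|=\|\eta\|_*=1,\qquad (r\Gamma,v,-m\eta)\in W.
\]
Let $c:=\langle\eta,\Gamma\rangle\in[-1,1]$. Along any $C^1$ curve in $Z$ on which $m,\Gamma,\eta$ are $C^1$, Lemma~\ref{lem:contact} gives $dv=m\langle\eta,d(r\Gamma)\rangle$, that is,
\begin{equation}\label{eq:identity}
\frac1r\Big(\frac{dv}{m}-c\,dr\Big)=\langle\eta,d\Gamma\rangle.
\end{equation}
On $Z_0:=\{z\in Z\mid |c(z)|<1\}$ we define the covector field
\[
\omega:=\frac{1}{r\sqrt{1-c^2}}\Big(\frac{dv}{m}-c\,dr\Big).
\]

\begin{remark}
The convex cone attached to $z$ is $\{(\dot r,\dot v)\mid\dot v\ge m(z)|\dot r|\}$, and $-\omega(z)$ is an interior point of its polar. The form $\omega$ need not be closed. We first bound its integral along definable curves, and then along curves that follow the cones.
\end{remark}

The next proof combines the one-variable Yomdin--Gromov parametrization \cite{Gro} with Glaeser's inequality for nonnegative functions \cite{Gl}.

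\begin{lemma}\label{lem:curves}
For every definable family of curves $z\colon(0,1)\to Z_0$, the integrals $\int_0^1|\omega(\dot z)|\,dt$ are uniformly bounded.
\end{lemma}

\begin{proof}
By (D1) we may cut each curve into a bounded number of arcs on which $z,m,\Gamma,\eta$ are $C^2$. We may also assume that on each arc either $\Gamma$ is constant, or one coordinate $u=\Gamma_j$ has a nonvanishing derivative that is largest in absolute value. In the first case $\omega$ vanishes along the arc by \eqref{eq:identity}.

In the second case use $u\in(u_0,u_1)$ as the parameter, so that $|\Gamma_i'|\le1$ for all $i$. After a further bounded subdivision, each $\Gamma_i''$ is monotone and has constant sign. Integrating it towards the end where its modulus is larger gives
\[
|\Gamma_i''(u)|\le\frac{2}{\min\{u-u_0,u_1-u\}}.
\]
The length $L:=u_1-u_0$ is bounded in terms of the norm. Extend $\Gamma$ continuously to $[u_0,u_1]$ and substitute $u=u_0+L(1-\cos\tau)/2$ with $\tau\in\R$. We have $(du/d\tau)^2=(u-u_0)(u_1-u)$ and $|d^2u/d\tau^2|\le L/2$. Hence $\tau\mapsto\Gamma$ is $C^1$ on $\R$, and the second derivatives of its coordinates are at most $5L/2$ in modulus outside $\pi\mathbb Z$. Its derivative is therefore $\Lambda$-Lipschitz for $\|\cdot\|$, where $\Lambda$ depends only on the norm.

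Fix $\eta_0$ with $\|\eta_0\|_*=1$. Each function $g=1\pm\langle\eta_0,\Gamma\rangle$ is nonnegative on $\R$ and has a $\Lambda$-Lipschitz derivative. Evaluating it at $\tau-g'(\tau)/\Lambda$ shows that $g'^2\le2\Lambda g$. Taking $\eta_0=\eta(\tau)$, we obtain
\[
\langle\eta,d\Gamma/d\tau\rangle^2\le2\Lambda(1-|c|)\le2\Lambda(1-c^2).
\]
By \eqref{eq:identity}, the arc contributes at most $\pi\sqrt{2\Lambda}$ to the integral.
\end{proof}

\begin{lemma}\label{lem:planar}
Let $D\subset Z_0$ be open. Assume that $m$ and $c$ are $C^2$ on $D$, and that $c$ and $d\omega/(dr\wedge dv)$ have constant sign there. Let $z=(r,v)\colon J\to\R^2$ be locally absolutely continuous, with $v$ nondecreasing and $\omega(\dot z)\ge0$ almost everywhere on $z^{-1}(D)$. Then, for every compact definable set $K\subset D$,
\[
\int_{z^{-1}(K)}\omega(\dot z)\,dt\le\int_{\partial K}|\omega|.
\]
\end{lemma}

\begin{proof}
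Write $\omega=A(dv-b\,dr)$, where $A>0$ and $b=cm$. Choose a compactly supported $C^2$ function $\tilde b$ on $\R^2$ that equals $b$ near $K$. Let $h(r,v)$ be the value at $r=0$ of the solution of $dv/dr=\tilde b$ through $(r,v)$. This function need not be definable. It is $C^2$ and satisfies $h_v>0$ and $h_r+\tilde bh_v=0$. Near $K$ we thus have
\[
\omega=\mu\,dh,\qquad d\omega=h_v(\mu_r+b\mu_v)\,dr\wedge dv,\qquad\text{where }\mu:=A/h_v>0.
\]

Call a connected component of a set $K\cap\{h=y\}$ a \emph{leaf}. The level sets of $h$ are graphs over the whole $r$-axis, so a leaf $L$ is a compact arc, possibly a point, with its ends on $\partial K$. By the sign assumption, $\mu$ is monotone along $L$. Hence it attains its maximum over $L$ at a point $e(L)\in L\cap\partial K$.

Let $E$ be the set of times $t$ such that $z(t)\in K$, $\dot z(t)$ exists and $\omega(\dot z(t))>0$. We claim that for each leaf $L$ there is at most one $t\in E$ with $z(t)\in L$. Suppose that $t_1<t_2$ are two such times. Since $v$ is monotone, $v(t)$ lies in the projection of $L$ to the $v$-axis for all $t\in[t_1,t_2]$.

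If $c=0$, this projection is a point, which contradicts $\dot v(t_1)>0$. Otherwise $L$ is a graph $r=\sigma(v)$ with $\sigma'=1/b$. Put
\[
g(t):=\operatorname{sign}(c)\,\big(\sigma(v(t))-r(t)\big),\qquad t\in[t_1,t_2].
\]
This absolutely continuous function vanishes at $t_1$ and $t_2$. Its right derivative at $t_1$ is $(\dot v-b\dot r)/|b|>0$. When $|g|$ is small, $z(t)$ lies in a fixed compact neighbourhood of $L$ in $D$, on which $1/|b|$ has a Lipschitz constant $\Lambda$. At almost all such times,
\[
\dot g\ \ge\ \frac{\dot v-b(z)\dot r}{|b(z)|}-\Lambda|g|\dot v\ \ge\ -\Lambda|g|\dot v.
\]
By Gronwall's lemma, $g$ cannot return to zero once it is positive. This contradiction proves the claim.

Distinct leaves have distinct points $e(L)$. We apply the area formula first to $h\circ z$ and then to the finitely many $C^1$ arcs of $\partial K$:
\[
\int_E\omega(\dot z)\,dt=\int_\R\sum_{\substack{t\in E\\ h(z(t))=y}}\mu(z(t))\,dy
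\le\int_\R\sum_{\substack{e\in\partial K\\ h(e)=y}}\mu(e)\,dy=\int_{\partial K}|\omega|.\qedhere
\]
\end{proof}

\section{The gradient conjecture and optimality conditions at infinity}\label{sec:main}

\subsection{A uniform rotation bound}

Let $x$ be a steepest descent curve, and put $r:=\|x\|$, $v:=-f\circ x$ and $z:=(r,v)$. Note that $|\dot r|\le\|\dot x\|$. By \eqref{eq:chain}, at almost every time with $\dot x\ne0$ we have $\dot v=\|\xi\|_*\|\dot x\|>0$ for some $\xi\in G[z]$. On the other hand, $\dot v=0$ almost everywhere on $\{v\in V\}$, and $\dot x=0$ almost everywhere on $\{x=0\}$. Therefore
\begin{equation}\label{eq:cone}
\dot v\ge m(z)\|\dot x\|\ \text{ a.e.\ on }z^{-1}(Z),\qquad \dot x=0\ \text{ a.e.\ elsewhere}.
\end{equation}

We will use only \eqref{eq:cone} and the monotonicity of $v$. This allows us to assume that $v$ is locally absolutely continuous. Indeed, let $t(\tau)$ be the continuous nondecreasing inverse of $t\mapsto t+v(t)$, and replace $x,v$ by $x(t(\tau))$ and $\tau-t(\tau)$. The new $v$ is nondecreasing and $1$-Lipschitz. Almost everywhere on $\{t'>0\}$ the point $z$ is unchanged and both derivatives are multiplied by $t'$. Almost everywhere on $\{t'=0\}$ the new curve has zero velocity. So \eqref{eq:cone} persists. Integrals that are positively homogeneous of degree one in $\dot x$ do not change.

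\begin{lemma}\label{lem:along}
In this setting the following statements hold.
\begin{enumerate}[\rm (i)]
\item Almost everywhere on $z^{-1}(Z_0)$,
\[
\omega(\dot z)\ge\frac{\|\dot x\|-c\dot r}{r\sqrt{1-c^2}}\ge\frac{\sqrt{\|\dot x\|^2-\dot r^2}}{r}.
\]
\item Almost everywhere on $z^{-1}(Z\setminus Z_0)$, we have $\|\dot x\|=c\dot r$.
\item We have $\int_{z^{-1}(Z_0)}\omega(\dot z)\,dt\le C$, where $C$ depends neither on the curve nor on the parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This follows from \eqref{eq:cone} and the identity
\[
(p-cq)^2-(1-c^2)(p^2-q^2)=(cp-q)^2.
\]

For the other parts, decompose $Z$ into a bounded number of cells, compatibly with $Z_0$ and with $v$ as the base coordinate. We require that $m,\Gamma,\eta$ be $C^2$ on every cell. After a refinement, $c$ and $d\omega/(dr\wedge dv)$ have constant sign on every open cell in $Z_0$. By Lemma~\ref{lem:tangent}, at almost every time with $z\in Z$ the vector $\dot z$ is tangent to the cell containing $z$.

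(ii) If $|c(z_0)|=1$, then $\langle\eta(z_0),\Gamma(\cdot)\rangle$ has an extremum at $z_0$. So the right side of \eqref{eq:identity} vanishes on vectors tangent to the cell at $z_0$. Hence $\|\dot x\|\le\dot v/m=c\dot r\le\|\dot x\|$.

(iii) We bound the contribution of each cell in $Z_0$. On a cell where $v$ is constant we have $\dot v=0$, and so $\dot z=0$ by \eqref{eq:cone}.

A graph $r=\sigma(v)$ contributes at most $\int|\omega(\sigma'(v),1)|\,dv$, because $v(t)$ is monotone. Lemma~\ref{lem:curves} bounds this integral.

An open cell $D$ is exhausted by the compact sets
\[
K_\delta:=\{z\in D\mid |z|\le1/\delta,\ \operatorname{dist}(z,\R^2\setminus D)\ge\delta\},\qquad\delta>0.
\]
These form a definable family. By (D1) and Lemma~\ref{lem:curves}, $\int_{\partial K_\delta}|\omega|$ is bounded independently of $\delta$ and of the parameters. By (i) we may apply Lemma~\ref{lem:planar}. Letting $\delta\to0$ completes the proof.
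\end{proof}

We now obtain the first main result.

\begin{theorem}\label{thm:rotation}
Let $(f_p,G_p)$ be a definable family in which each $G_p$ is a stratified gradient of $f_p$. There is a constant $C$ such that, for every $p$, every $a\in\R^n$ and every steepest descent curve $x$ of $(f_p,G_p)$,
\begin{equation}\label{eq:rotation}
\int_{\{x\ne a\}}\frac{\sqrt{\|\dot x\|^2-\dot r^2}}{r}\,dt\le C,\qquad\text{where }r:=\|x-a\|.
\end{equation}
\end{theorem}

\begin{proof}
Translate $a$ to the origin and regard it as one more parameter. By \eqref{eq:cone} and Lemma~\ref{lem:along}(ii), the integrand vanishes almost everywhere outside $z^{-1}(Z_0)$. On that set, use parts (i) and (iii) of the lemma.
\end{proof}

\subsection{Radial monotonicity}

The integral in \eqref{eq:rotation} does not distinguish inward from outward motion. The next result does.

\begin{proposition}\label{prop:radial}
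Let $x\colon[0,T)\to\dom f$ be a steepest descent curve, where $T\le\infty$, and let $r:=\|x-a\|$. Suppose either that $x$ is unbounded and $\varepsilon=1$, or that $0<r(t)\to0$ as $t\to T$ and $\varepsilon=-1$. Then $\varepsilon\log r(t)\to+\infty$, and for some $t_0<T$,
\[
\int_{t_0}^T\frac{\sqrt{\|\dot x\|(\|\dot x\|-\varepsilon\dot r)}}{r}\,dt<\infty.
\]
\end{proposition}

\begin{proof}
Take $a=0$ and keep the notation above. Let $v_*:=\sup v\le+\infty$. The curve is not eventually constant, so \eqref{eq:cone} shows that $v(t)<v_*$ for all $t$. Consider the definable set
\[
Y:=\{z\in Z\mid\varepsilon c(z)\le0,\ \varepsilon\log r\ge0\}.
\]

We first show that $\|\dot x\|/r$ is integrable on $z^{-1}(Y)$ near $T$. This is clear if the slices $Y_v$ are empty for $v$ near $v_*$ from below. Otherwise they are all nonempty there. Let $\sigma(v)\in Y_v$ be any definable selection. Along it, \eqref{eq:identity} gives, near $v_*$,
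\[
\frac1{\sigma m}=c\,(\log\sigma)'+\langle\eta,\Gamma'\rangle\le\max\{0,-(\varepsilon\log\sigma)'\}+\|\Gamma'\|.
\]
The function $\varepsilon\log\sigma$ is nonnegative and eventually monotone. The coordinates of $\Gamma$ are bounded and eventually monotone. Hence $1/(\sigma m)$ is integrable near $v_*$.

Put $\psi(v):=\sup_{r\in Y_v}1/(r\,m(r,v))$. If $\psi$ were infinite near $v_*$, some selection would make $1/(\sigma m)$ exceed $1/(v_*-v)$, or exceed $1$ when $v_*=\infty$. Thus $\psi$ is finite near $v_*$. A selection with $1/(\sigma m)\ge\psi/2$ shows that it is integrable there. Since $\|\dot x\|/r\le\psi(v)\dot v$ on $z^{-1}(Y)$, the assertion follows.

Next, consider times with $\varepsilon c>0$ and $\varepsilon\dot r\le0$. Lemma~\ref{lem:along} gives $\|\dot x\|/r\le\omega(\dot z)$ if $z\in Z_0$, and $\dot x=0$ otherwise. Altogether, for some $t_0$, the function $\|\dot x\|/r$ is integrable on
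\[
B:=\{t\ge t_0\mid\varepsilon\log r\ge0,\ \varepsilon\dot r\le0\}.
\]
So $\max\{0,\varepsilon\log r\}$ has finite negative variation on $[t_0,T)$. It is unbounded, and hence tends to $+\infty$. Increase $t_0$ so that it is positive from then on.

On $B$ the integrand in the statement is at most $\sqrt2\,\|\dot x\|/r$. Elsewhere $\varepsilon\dot r\ge0$, and it is at most the integrand in \eqref{eq:rotation}.
\end{proof}

\subsection{Subgradient curves}

The second main result is the gradient conjecture for nonsmooth functions. Its last part is a directional counterpart of the Fermat rule at infinity in \cite{NP}.

\begin{theorem}\label{thm:euclid}
Let $f\colon\R^n\to\R\cup\{+\infty\}$ be lower semi-continuous and definable, and let $x\colon[0,T)\to\dom f$ be a subgradient curve.
\begin{enumerate}[\rm (i)]
\item For every $a\in\R^n$, the curve $(x-a)/|x-a|$, defined where $x\ne a$, has total length at most $C$. The constant $C$ depends only on $f$ and can be chosen uniformly in definable families.
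\item If $x(t)\to a$ and $x(t)\ne a$, then $(x(t)-a)/|x(t)-a|$ converges.
\item If $x$ is unbounded, then $|x(t)|\to\infty$ and $x(t)/|x(t)|$ converges to some $\theta_\infty$. Moreover, for some $t_0<T$,
\[
\int_{t_0}^T\Big|\frac{\dot x}{|\dot x|}-\frac{x}{|x|}\Big|\,d\ell<\infty,\qquad\text{where }d\ell:=\frac{|\dot x|}{|x|}\,dt.
\]
\item If $x$ is unbounded and $f\circ x$ is bounded below, then there are $t_k\to T$ and nonzero $\xi_k\in\partial f(x(t_k))$ such that
\[
|x(t_k)|\,|\xi_k|\to0\qquad\text{and}\qquad\xi_k/|\xi_k|\to-\theta_\infty.
\]
\end{enumerate}
The same statements hold with $\partial f$ replaced by any stratified gradient.
\end{theorem}

\begin{proof}
With $r=|x-a|$ and $\theta=(x-a)/r$ we have
\[
r^2|\dot\theta|^2=|\dot x|^2-\dot r^2,\qquad\big|\dot x-|\dot x|\theta\big|^2=2|\dot x|(|\dot x|-\dot r).
\]
The Clarke subgradients of a definable family form a definable family. Hence Theorem~\ref{thm:rotation} gives (i), and (ii) follows. Part (iii) follows from (i) and Proposition~\ref{prop:radial}.

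For (iv), take $\xi=-\dot x$. By \eqref{eq:chain} and the monotonicity of $f\circ x$,
\[
\int_{t_0}^T|x|\,|\xi|\,d\ell=\int_{t_0}^T|\dot x|^2\,dt\le f(x(t_0))-\inf f\circ x<\infty.
\]
Thus $|x||\xi|+\big|\xi/|\xi|+x/|x|\big|$ is integrable for $d\ell$. Every interval $[t,T)$ has infinite $d\ell$-measure, because $\log|x|\to\infty$. So this sum tends to zero along a sequence $t_k\to T$ of times at which $0\ne\xi\in\partial f(x)$.
\end{proof}

For instance, the gradient trajectories of all polynomials of degree $d$ in $n$ variables satisfy (i) with one constant $C(n,d)$.

\begin{example}\label{ex:networks}
Consider a network built from affine or convolutional layers with biases, ReLU, max-pooling, skip connections and softmax. Its empirical exponential, logistic or cross-entropy loss $\mathcal L$ is locally Lipschitz and definable in $\R_{\exp}$, which is o-minimal \cite{Wi}.

Let $w$ be any solution of $\dot w\in-\partial\mathcal L(w)$ on $[0,\infty)$. Since $(\mathcal L\circ w)'=-|\dot w|^2$, the set of times with $w=0$ is empty or an interval. By Theorem~\ref{thm:euclid}, either $w$ is eventually zero or $w/|w|$ converges. Regarding the data as parameters, we see that the length of $w/|w|$ is bounded in terms of the architecture, the loss and the number of samples alone. No condition on the data or the initial point is needed. This answers the question of \cite{JT} on directional convergence of the flow without homogeneity.
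\end{example}

\section{Steepest descent in other norms}\label{sec:norms}

For a general norm, the integrand in \eqref{eq:rotation} can be much smaller than the speed of $\theta:=(x-a)/\|x-a\|$. The following lemma converts the bound into a length estimate.

\begin{lemma}\label{lem:polynomial}
Let $\phi:=\|\cdot\|^q$ with $q>1$. Suppose that a polynomial map $P$ and a constant $K$ satisfy
\begin{equation}\label{eq:bregman}
|P(y')-P(y)|^2\le K\big(\phi(y')-\phi(y)-\langle\zeta,y'-y\rangle\big)
\end{equation}
whenever $\|y\|=1$, $\|y'\|\le4$ and $\zeta\in\partial\phi(y)$. Then, in the setting of Theorem~\ref{thm:rotation}, the curves $P\circ\theta$ have uniformly bounded length.
\end{lemma}

\begin{proof}
At a time of differentiability write $\dot x/r=b\theta+h$, where $b=\dot r/r$ and $h=\dot\theta$. By \eqref{eq:rotation}, it suffices to prove
\begin{equation}\label{eq:dP}
|dP(\theta)h|^2\le K'\big(\|b\theta+h\|^2-b^2\big).
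\end{equation}
If $\|h\|\ge3|b|$, the bracket is at least $\|h\|^2/3$, and \eqref{eq:dP} is clear.

Otherwise put $k:=h/b$, so that $\|k\|<3$. For $\zeta\in\partial\phi(\theta(t))$, the function $\langle\zeta,\theta(\cdot)\rangle$ is maximal at $t$, whence $\langle\zeta,k\rangle=0$. In particular $1\le\|\theta+k\|\le4$. For $0\le\tau\le1$, inequality \eqref{eq:bregman} and convexity give
\[
|P(\theta+\tau k)-P(\theta)|^2\le K(\phi(\theta+k)-1)\le K''(\|\theta+k\|^2-1).
\]
The derivative at $0$ of a polynomial of bounded degree is bounded by a constant times its supremum on $[0,1]$. Hence $|dP(\theta)k|^2\le K'(\|\theta+k\|^2-1)$. Multiplying by $b^2$ gives \eqref{eq:dP}.
\end{proof}

\begin{theorem}\label{thm:lp}
Let $\|\cdot\|$ be an $\ell_p$ norm or a Schatten $p$-norm, with $1<p<\infty$. Let $x\colon[0,T)\to\dom f$ be a steepest descent curve of a definable function $f$ with a stratified gradient. If $x$ avoids $a$, then $(x-a)/\|x-a\|$ converges as $t\to T$. If $x$ is unbounded, then $\|x\|\to\infty$ and $x/\|x\|$ converges. For $p\le2$ these radial projections have uniformly bounded length.
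\end{theorem}

\begin{proof}
An o-minimal structure remains o-minimal when $\exp$ is adjoined \cite{Sp}, so we may assume that the norm is definable. The unit sphere is compact. By Lemma~\ref{lem:polynomial} and Proposition~\ref{prop:radial}, it is therefore enough to find an injective $P$ satisfying \eqref{eq:bregman}. We treat matrices; diagonal matrices give the $\ell_p$ case.

For $p\le2$ the function $\|\cdot\|^2$ is strongly convex \cite{BCL}. We take $q=2$ and let $P$ be the identity.

For $p>2$ take $q=p$. Given a singular value decomposition $A=U\Sigma V^{T}$ and a function $\chi$ with $\chi(0)=0$, write $\chi[A]:=U\chi(\Sigma)V^{T}$. If $\chi$ is locally Lipschitz on $[0,\infty)$, then so is $A\mapsto\chi[A]$. To see this, extend $\chi$ as an odd function and pass to the symmetric matrix $\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$. For symmetric matrices $S,S'$ with orthonormal eigenvectors $u_i,u_j'$ and eigenvalues $\lambda_i,\lambda_j'$, one has
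\[
|\chi(S)-\chi(S')|^2=\sum_{i,j}\big(\chi(\lambda_i)-\chi(\lambda_j')\big)^2\langle u_i,u_j'\rangle^2,
\]
which gives the claim.

In particular, $\nabla\phi(A)=pU\Sigma^{p-1}V^{T}$ is locally Lipschitz. Evaluate the nonnegative function $g:=\phi-\phi(y)-\langle\nabla\phi(y),\cdot-y\rangle$ at $y'-\nabla g(y')/\Lambda$, with $\Lambda$ large. On bounded sets this gives
\[
|\nabla\phi(y')-\nabla\phi(y)|^2\le2\Lambda g(y').
\]
Choose an integer $k$ with $2k+1\ge p-1$. The polynomial map
\[
P(A):=A(A^TA)^k=U\Sigma^{2k+1}V^{T}
\]
is injective, and it is a locally Lipschitz function of $\nabla\phi(A)$. Thus \eqref{eq:bregman} holds.
\end{proof}

We finish by showing that a hypothesis on the norm is needed.

\begin{example}\label{ex:flat}
Suppose that the unit sphere contains a segment $[y_0,y_1]$ with $y_0\ne y_1$. Choose $\xi$ with $\|\xi\|_*=\langle\xi,y_0\rangle=\langle\xi,y_1\rangle=1$, and let $f:=-\langle\xi,\cdot\rangle$. Let $\dot x$ alternate between $y_0$ and $y_1$ on the intervals $[k!,(k+1)!]$. Then $x$ is a steepest descent curve, and $x/\|x\|$ accumulates at both $y_0$ and $y_1$.
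\end{example}

\begin{theorem}\label{thm:spiral}
There are a strictly convex semi-algebraic norm on $\R^{49}$, a $C^2$ function $f$ definable in $\R_{\exp}$, and a steepest descent curve $x$ of $(f,\nabla f)$ such that $\|x\|\to\infty$ and $x/\|x\|$ has no limit.
\end{theorem}

\begin{proof}
Let $\mathcal P$ be the $49$-dimensional space spanned by the products of $1,\beta,\dots,\beta^6$ with $1,\cos j\varphi,\sin j\varphi$, where $j=1,2,3$. Let $w(\beta,\varphi)\in\R^{49}$ be the vector of these products. Put
\[
X:=\beta\,\partial_\varphi-\beta^2\partial_\beta,\qquad y:=w+Xw.
\]
We identify $Q\in\mathcal P$ with its coefficient vector, so that $\langle Q,w\rangle=Q$ and $\langle Q,y\rangle=Q+XQ$. Note that $X$ commutes with $\partial_\varphi$, and that $X(\beta^ig(\varphi))=\beta^{i+1}(g'-ig)$. Points $p,q$ will range over $(0,\epsilon)\times(\R/2\pi\mathbb Z)$, with $\epsilon$ small.

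\subsubsection*{Step 1: Supporting functionals}
For $0<b<\epsilon$ and $\frac14\le\sigma\le\frac34$ define
\begin{align*}
H&:=\big(\beta-b+\tfrac b2\sin\varphi\big)^2+\sigma b^2(1-\cos\varphi)+(1-\cos\varphi)^3,\\
Q&:=\sum_{j=0}^4(-X)^jH+L,\qquad L:=l_0+l_1(\beta-b)+l_2\sin\varphi.
\end{align*}
Then $Q\in\mathcal P$ and $Q+XQ=H+E$, where $E:=X^5H+L+XL$. At $(b,0)$, the value and the two first derivatives of $L+XL$ are
\[
l_0-b^2l_1+bl_2,\qquad(1-2b)l_1+l_2,\qquad l_2.
\]
Those of $X^5H$ are $O(b^4)$, since $X^5H$ is divisible by $\beta^5$. So there is a unique choice of the $l_i$ for which $E$ and its gradient vanish at $(b,0)$, and it satisfies $l_i=O(b^4)$.

The second derivatives of $E$ are then $O(\beta^3+b^4)$. For $0<\beta<\epsilon$ and $|\varphi|\le\pi$, Taylor's formula gives
\[
|E|\le C\max\{\beta,b\}^3\big((\beta-b)^2+\varphi^2\big)\le C'\epsilon\big((\beta-b)^2+b^2\varphi^2\big).
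\]
Also $H\ge2\kappa\big((\beta-b)^2+b^2\varphi^2+\varphi^6\big)$ for an absolute constant $\kappa>0$. For small $\epsilon$ it follows that
\begin{equation}\label{eq:support}
Q+XQ\ge\kappa\big((\beta-b)^2+\varphi^6\big),\qquad(Q+XQ)(b,0)=0.
\end{equation}

Next we have
\[
H_\varphi=b(\beta-b)\cos\varphi+b^2\big(\tfrac12\cos\varphi+\sigma\big)\sin\varphi+3(1-\cos\varphi)^2\sin\varphi.
\]
The last term vanishes to fifth order at $\varphi=0$. At $(b,0)$ we therefore get $H_\varphi=0$, $XH_\varphi=b^3(\sigma-\frac12)$, and $X^jH_\varphi=O(b^4)$ for $j=2,3,4$. Hence
\[
Q_\varphi(b,0)=b^3\big(\tfrac12-\sigma\big)+O(b^4).
\]
The left side is affine in $\sigma$, with coefficients rational in $b$. For small $\epsilon$ it has a unique zero $\sigma(b)\in(\frac14,\frac34)$, which is rational in $b$. We fix this value of $\sigma$.

For $p=(b,\varphi_0)$ let $Q_p(\beta,\varphi):=Q(\beta,\varphi-\varphi_0)$ and $\xi_p:=1-\lambda Q_p\in\mathcal P$. The vectors $Q_p$ are bounded and $y$ is Lipschitz. By \eqref{eq:support}, we can choose first $\lambda>0$ and then $\delta>0$ so small that, for all $p,q$,
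\begin{equation}\label{eq:jets}
\langle\xi_p,y(p)\rangle=1,\qquad0\le\langle\xi_p,y(q)\rangle\le1-\delta|y(p)-y(q)|^6.
\end{equation}
We also require $\delta(2\sup|y|)^6<1$.

\subsubsection*{Step 2: The norm}
Define
\[
\Phi(x):=\sup_p\big(\langle\xi_p,x\rangle+\delta|x-y(p)|^6\big),\qquad B:=\{x\mid\Phi(x)\le1,\ \Phi(-x)\le1\}.
\]
The function $\Phi$ is finite and coercive. It is semi-algebraic, because the data depend algebraically on $(b,\cos\varphi_0,\sin\varphi_0)$. It is strictly convex, by the uniform inequality
\[
\tfrac12\big(|u|^6+|u'|^6\big)\ge\big|\tfrac{u+u'}2\big|^6+\big|\tfrac{u-u'}2\big|^6.
\]
Since $\Phi(0)<1$, the set $B$ is the unit ball of a strictly convex semi-algebraic norm. By \eqref{eq:jets}, $\Phi(y(p))=1$ and $\Phi(-y(p))<1$. Moreover $\langle\xi_p,\cdot\rangle\le1$ on $B$. Hence $\|y(p)\|=\|\xi_p\|_*=1$.

\subsubsection*{Step 3: The function and the curve}
Let $x_0,x_1,x_2$ be the coordinates corresponding to $1,\cos\varphi,\sin\varphi$. Where $x_0>e^{1/\epsilon}$ and $(x_1,x_2)\ne0$, put
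\[
p(x):=\big(1/\log x_0,\ \arg(x_1+ix_2)\big),\qquad\Pi(x):=x_0\,w(p(x)).
\]
Take a semi-algebraic $C^2$ function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
f(x):=-x_0+\lambda\,\chi(x_0-e^{1/\epsilon})\,\chi(x_1^2+x_2^2)\,\langle Q_{p(x)},x-\Pi(x)\rangle,
\]
with the second term extended by zero. This function is $C^2$ and definable in $\R_{\exp}$.

For large $s$ consider $x(s):=e^sw(p_s)$, where $p_s:=(1/s,\log s)$. Then $\Pi(x(s))=x(s)$ and $\dot x(s)=e^sy(p_s)$. The range of $d\Pi(x(s))$ is spanned by $y(p_s)$ and $w_\varphi(p_s)$. By Step~1, $Q_{p_s}$ is orthogonal to both. Consequently $\nabla f(x(s))=-\xi_{p_s}$, and
\[
\langle\nabla f(x),\dot x\rangle=-e^s=-\|\nabla f(x)\|_*\|\dot x\|.
\]
So $x$ is a steepest descent curve. It tends to infinity, and its directions accumulate on the whole closed curve $\varphi\mapsto w(0,\varphi)/\|w(0,\varphi)\|$.
\end{proof}

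\begin{thebibliography}{99}

\bibitem{BCL} K.~Ball, E.~A. Carlen and E.~H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. \textbf{115} (1994), 463--482.

\bibitem{BDLS} J.~Bolte, A.~Daniilidis, A.~Lewis and M.~Shiota, \emph{Clarke subgradients of stratifiable functions}, SIAM J. Optim. \textbf{18} (2007), 556--572.

\bibitem{BP} J.~Bolte and E.~Pauwels, \emph{Conservative set valued fields, automatic differentiation, stochastic gradient methods and deep learning}, Math. Program. \textbf{188} (2021), 19--51.

\bibitem{Cai} Y.~Cai, K.~Zhou, J.~Wu, S.~Mei, M.~Lindsey and P.~L. Bartlett, \emph{Implicit bias of gradient descent for non-homogeneous deep networks}, ICML, 2025.

\bibitem{DHL} A.~Daniilidis, M.~Haddou and O.~Ley, \emph{A convex function satisfying the {\L}ojasiewicz inequality but failing the gradient conjecture both at zero and infinity}, Bull. Lond. Math. Soc. \textbf{54} (2022), 590--608.

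\bibitem{DJK} T.~Do, A.~Jentzen and B.~Kuckuck, \emph{On the gradient conjecture at infinity: Finite spherical length for gradient trajectories of definable potentials}, arXiv:2610.29211, 2026.

\bibitem{vdD} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem{Gl} G.~Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier \textbf{13} (1963), 203--210.

\bibitem{Gr} V.~Grandjean, \emph{On the limit set at infinity of a gradient trajectory of a semialgebraic function}, J. Differential Equations \textbf{233} (2007), 22--41.

\bibitem{Gro} M.~Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque \textbf{145--146} (1987), 225--240.

\bibitem{JT} Z.~Ji and M.~Telgarsky, \emph{Directional convergence and alignment in deep learning}, NeurIPS, 2020; arXiv:2006.06657.

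\bibitem{Ku} K.~Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier \textbf{48} (1998), 769--783.

\bibitem{KMP} K.~Kurdyka, T.~Mostowski and A.~Parusi\'nski, \emph{Proof of the gradient conjecture of R.~Thom}, Ann. of Math. \textbf{152} (2000), 763--792.

\bibitem{KP} K.~Kurdyka and A.~Parusi\'nski, \emph{Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. \textbf{43} (2006), 137--177.

\bibitem{Mi} A.~Miele, \emph{Extremization of linear integrals by Green's theorem}, in Optimization Techniques (G.~Leitmann, ed.), Academic Press, 1962.

\bibitem{NP} M.~T. Nguyen and T.-S. Pham, \emph{Clarke's tangent cones, subgradients, optimality conditions and the Lipschitzness at infinity}, arXiv preprint, November 2022.

\bibitem{Sp} P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.

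\bibitem{TVK} N.~Tsilivis, G.~Vardi and J.~Kempe, \emph{Flavors of margin: Implicit bias of steepest descent in homogeneous neural networks}, ICLR, 2025.

\bibitem{Wi} A.~J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\end{thebibliography}

\end{document}
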